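# Hyperbolic trapping with no resonances in any strip

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge4$ and $d\in(2,2n-2)$ we construct a smooth metric on $\mathbb R^n$, Euclidean outside a compact set, whose trapped set is uniformly hyperbolic and has dimension $d$ in an energy window. The fractal Weyl law predicts at least about $h^{-d/2}$ resonances within $O(h)$ of the window. We prove that there are none. This strengthens the counterexamples of Bony, Fujiié, Ramond and Zerzeri.

## 1. Results

We consider the self-adjoint scalar operators on $\mathbb R^n$
$$P=-h^2\Delta_g+\tfrac hi\big(\mathbf v+\tfrac12\operatorname{div}_g\mathbf v\big)+\mathbf c+h^2W. \tag{1}$$
Here $g$ is a smooth metric, Euclidean outside a compact set. The vector field $\mathbf v$ and the functions $\mathbf c,W$ are real, smooth and compactly supported. The principal symbol is $p=|\cdot|_g^2+\langle\mathbf v,\cdot\rangle+\mathbf c$. The Weyl quantization of $p$ is conjugate, by $(\det g)^{1/4}$, to (1) with a particular $W$. So (1) includes the basic class (1.1)–(1.2) of [BFRZ].

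Let $K(I)$ be the union of the bounded trajectories of $H_p$ in $p^{-1}(I)$, and write $K(E)=K(\{E\})$. Below, $I\subset(0,\infty)$ is a compact interval of positive length.

### Previous results

Sjöstrand [Sj] proved the fractal Weyl bound
$$\#\big(\operatorname{Res}(P)\cap(I+i[-Ah,0])\big)=O(h^{-d/2-0}), \tag{2}$$
where $d$ is the Minkowski dimension of the trapped set in a slightly larger window. For smooth operators with uniformly hyperbolic trapped sets, see [SZ2, NSZ2]. Later work, most recently [Cu, So], lowers the exponent in strips of limited depth.

The *fractal Weyl conjecture* ([LSZ]; see also [Zw2, Conjecture 5]) predicts that for hyperbolic trapping the order in (2) is attained when $A$ is large. A much weaker prediction is that trapping produces infinitely many high-frequency resonances in some strip. For obstacles this is Ikawa's *modified Lax–Phillips conjecture*. See [CP] for analytic convex obstacles, and [Sch] for metrics under additional hypotheses.

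The best previous counterexample to the sharpness of (2) that I know of is [BFRZ, Theorem 1.1]. For each $d\in[1,n]$ it gives an operator with $\dim K(I)=d$ and $O(1)$ resonances in $I+i[-Ah,0]$. These operators are non-self-adjoint, of order four, or matrix-valued. Their trapped set consists of two fixed points and heteroclinic orbits, so it is not a hyperbolic set of the kind in the conjecture. This configuration cannot occur in the class (1) [BFRZ, Proposition 3.1].

### New results

Say that $P$ has property **(NR)** on $I$ if the following holds. For every $A>0$ and $\chi\in C_c^\infty(\mathbb R^n)$ there are $C,h_0>0$ such that, for $h<h_0$,
$$\operatorname{Res}(P)\cap(I+i[-Ah,0])=\emptyset,\qquad \|\chi(P-z)^{-1}\chi\|\le h^{-C}\ \text{ on } I+i[-Ah,0].$$

**Theorem 1.** *Let $n\ge4$ and $2<d<2n-2$. There is a smooth metric $g$ on $\mathbb R^n$, Euclidean outside a compact set, with the following properties for every $E>0$ and every $I$.*

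1. *The trapped set $K(E)$ of the geodesic flow is uniformly hyperbolic. It consists of two suspensions of a full shift, exchanged by time reversal.*
2. *$K(I)$ has Hausdorff dimension $d$. If $d<n+2$, its packing and Minkowski dimensions also equal $d$.*
3. *For every $W\in C_c^\infty(\mathbb R^n;\mathbb R)$, the operator $h^2(-\Delta_g+W)$ has property (NR) on $I$.*

*In particular, $-\Delta_g$ has only finitely many resonances $\lambda$ in each strip $\{\operatorname{Re}\lambda\ge1,\ -A\le\operatorname{Im}\lambda\le0\}$.*

A trapping metric always has $\dim K(I)\ge2$. Smaller dimensions are covered by the next result.

**Theorem 2.** *Let $n\ge4$, $1<d<n-1$ and $I=[\frac12,\frac32]$. There are $g,\mathbf v,\mathbf c$ such that $K(I)=K(1)$ has Hausdorff, packing and Minkowski dimension $d$, and (1) has property (NR) on $I$ for every $W$.*

Compared with [BFRZ], the number of resonances drops from $O(1)$ to zero, the operators lie in the class (1), and $d$ ranges over $(1,2n-2)$. For $d>2$ the operator is a Laplacian with uniformly hyperbolic trapping. Hence both the fractal Weyl conjecture and the analogue of Ikawa's conjecture fail for compactly supported metric perturbations of $\mathbb R^n$, $n\ge4$.

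We do not treat $n\le3$, the endpoint $d=1$, pure potentials, obstacles or constant curvature. The examples of [BFRZ] also come with a smooth escape function. In Theorem 1 uniform hyperbolicity takes its place, and in Theorem 2 we claim neither.

### The idea

We build a ring in which a beam is split into an even number of beams of equal length, which are then recombined by an affine horseshoe. This horseshoe lies in a Lagrangian subspace $\{\eta=0\}$, so the action of an orbit does not depend on which beams it uses. Half of the beams pass through two foci and acquire the Maslov phase $-1$. The quantum return map therefore cancels to leading order at $\eta=0$, and hyperbolicity controls the rest.

Several ingredients have precedents. Degenerate resonance counts occur in a Walsh toy model [NZ]. Our weight is of the kind used for Ruelle resonances [BT, FRS]. Lemma 3 uses the anti-integrable limit [AA]. Confining geodesics by a family of convex spheres is an idea of Bangert and Röttgen [BR].

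## 2. The model metric

Write $n=1+k+l$ with $k\ge1$ and $l\ge2$. Let $\mathbb T=\mathbb R/16\mathbb Z$ and
$$\Omega=\mathbb T_t\times\mathbb R^k_x\times\mathbb R^l_y,\qquad y=(y_1,y').$$
The dual variables are $\tau,\xi,\eta$, and $\pi$ denotes projection to the base.

### 2.1 An affine horseshoe

Fix $\Lambda_0>2$ and let $\Lambda$ be close to $\Lambda_0$. The small constant $w\in(0,\frac18)$ is fixed in §2.2. Put
$$N=2^{l-1},\qquad L=\operatorname{diag}(\Lambda^{l-1},\Lambda^{-1},\dots,\Lambda^{-1}),\qquad Q=[-w,w]^l.$$
Then $N$ is even and $\det L=1$. Let $\alpha_1,\dots,\alpha_N$ be the midpoints of the $N$ equal subintervals of $[-w,w]$. Let $\alpha'_1,\dots,\alpha_N'$ be the points of $\{\pm\Lambda_0w/2\}^{l-1}$. Define
$$b_j=(-\alpha_j,\alpha_j'),\qquad \phi_j(y)=L(y+b_j).$$
The boxes
$$Q_j=Q\cap\phi_j^{-1}(Q)=\{|y_1-\alpha_j|\le w\Lambda^{1-l}\}\times[-w,w]^{l-1}$$
are pairwise disjoint, and so are the boxes $Q_j+b_j$. Fix slightly larger concentric closed boxes $D_j$, independent of $\Lambda$, with the same two disjointness properties.

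Let $\mathcal C_\Lambda$ be the set of points on bounded two-sided sequences $y^{(m+1)}=\phi_{j_m}(y^{(m)})$. Such sequences satisfy $y^{(m)}\in Q_{j_m}$ and correspond bijectively to $(j_m)\in\{1,\dots,N\}^{\mathbb Z}$. The set $\mathcal C_\Lambda$ is the product of two strongly separated self-similar sets, with $N$ pieces each and ratios $\Lambda^{1-l}$ and $\Lambda^{-1}$. Its Hausdorff and Minkowski dimensions are therefore
$$d_\Lambda=l\log2/\log\Lambda. \tag{3}$$
This expression takes every value in $(0,l)$ as $\Lambda$ ranges over $(2,\infty)$.

### 2.2 Realizing the horseshoe by geodesics

**A beam with two foci.** Choose $a\in C^\infty(\mathbb R;[-1,1])$ with $a=1$ outside $(1,7)$, with
$$a(t)=3-t\ \text{ for }|t-3|\le\tfrac12,\qquad a(t)=t-5\ \text{ for }|t-5|\le\tfrac12,$$
and with no zeros other than $3$ and $5$. Let $0\le\psi(t)\le1$ be smooth, supported in these two intervals, and equal to $1$ within distance $\frac14$ of $\{3,5\}$. Set
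$$\Theta(t,\vartheta)=\Big(t+\psi aa'(\cos\vartheta-1),\ a\big(\psi\sin\vartheta+(1-\psi)\vartheta\big)\Big).$$
For $t_0\in\{3,5\}$ and $s=t-t_0\in[-\frac14,\frac14]$ we have $\Theta=(t_0+s\cos\vartheta,\pm s\sin\vartheta)$. These are polar coordinates with signed radius, and they pull the Euclidean metric back to $dt^2+a^2d\vartheta^2$.

Also $\Theta(t,0)=(t,0)$, $d\Theta(t,0)=\operatorname{diag}(1,a)$, and the first component of $\Theta$ is $t+O(\vartheta^2)$. So for small $w$ the map $\Theta$ embeds $\{|\vartheta|<w,\ t\ne3,5\}$, and its first component has positive $t$-derivative. The push-forward of $dt^2+a^2d\vartheta^2$ is Euclidean near the foci $(t_0,0)$. It thus extends smoothly, as the Euclidean metric, to discs around them.

**The beams, $0\le t\le10$.** Define $\Theta_j:[0,10]\times D_j\to[0,10]\times\mathbb R^l$ as follows.

- For $t\le8$ and even $j$, it is the identity.
- For $t\le8$ and odd $j$, it acts by $\Theta$ on $(t,y_1-\alpha_j)$ and fixes $y'$. Its image stays in $[0,8]\times D_j$.
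- For $8\le t\le10$, it preserves $t$ and acts on $y$ by a smooth family of homotheties and translations. This family is the identity near $t=8$ and $y\mapsto y+b_j$ near $t=10$.

In the last step we keep the $N$ images disjoint by shrinking the boxes, moving them, and expanding them again. This is possible because $l\ge2$.

Put $a_j=a$ for odd $j$ and $a_j=1$ for even $j$. By a partition of unity there is a metric $\gamma$ on $[0,10]\times\mathbb R^l$, Euclidean near $t=0$, near $t=10$ and near the focal sets, such that
$$\Theta_j^*\gamma=dt^2+a_j(t)^2dy_1^2+|dy'|^2. \tag{4}$$

**The trunk, $10\le t\le16$.** Let $L_t=L^{\varsigma(t)}$, where $\varsigma$ is smooth, equal to $0$ for $t\le10.5$ and to $1$ for $t\ge11.5$. In the coordinates $\tilde y=L_t^{-1}y$, set $\gamma=dt^2+|L_t\,d\tilde y|^2$.

We obtain a smooth metric $\gamma_\Lambda$ on $\mathbb T\times\mathbb R^l$, depending smoothly on $\Lambda$. The geodesic leaving $(0,y)$, $y\in D_j$, in the direction $\partial_t$ has constant $y$ in the coordinates (4), and then constant $\tilde y$. After length $16$ it reaches $(0,\phi_j(y))$ with direction $\partial_t$.

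### 2.3 The variables $x$

Let $J\ge2$ be even and $S\ge12J$. For $1\le\nu\le J$ put $c_\nu=(\nu-\frac12)/J$ and $\mathcal I_\nu=[c_\nu-3/S,\,c_\nu+3/S]$. These intervals lie in $(0,1)$, at mutual distance at least $1/(2J)$. Choose $F\in C^\infty(\mathbb R)$ with
$$F\ge-4,\qquad F=14\text{ outside }(0,1),\qquad\{|F|\le3\}=\bigcup_\nu\mathcal I_\nu,$$
and $F(X)=(-1)^\nu S(X-c_\nu)$ on $\mathcal I_\nu$.

Take nonnegative $\beta\in C_c^\infty((12,13))$ and $\delta\in C_c^\infty((0,1))$, both of integral $1$. Put $\delta_\varepsilon(t)=\varepsilon^{-1/3}\delta(\varepsilon^{-1/3}(t-14))$ and
$$V_0=\beta(t)\sum_{i=1}^kx_i^3,\qquad V_\varepsilon=V_0+\frac{\varepsilon^2}{16}\,\delta_\varepsilon(t)\sum_{i=1}^k\int_0^{x_i/\varepsilon}F.$$
Then $V_\varepsilon-V_0=O(\varepsilon^{1/3})$ in $C^1_{\rm loc}$. The model metric on $\Omega$ is
$$G_{\varepsilon,\Lambda}=\gamma_\Lambda+|dx|^2+(e^{2V_\varepsilon}-1)\,dt^2.$$

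Consider a unit geodesic in the beams and the trunk with $\eta=0$ and $\dot t>0$. Use $t$ as its parameter, taking the coordinate in (4) inside the beams. Then $(x,\xi)$ solves
$$x'=\frac{e^{V_\varepsilon}\xi}{\sqrt{1-|\xi|^2}},\qquad\xi'=e^{V_\varepsilon}\sqrt{1-|\xi|^2}\;\nabla_xV_\varepsilon. \tag{5}$$
This system does not involve $j$, $\Lambda$ or $\Lambda_0$. Let $\Psi$ be its map from time $0$ to time $16$. Fix a small $c_0\in(0,\frac14)$. Let $\mathcal X_\varepsilon$ be the set of data at $t=0$ of solutions with $|x|,|\xi|\le c_0$ for all $t\in\mathbb R$.

**Lemma 3.** *We have $\mathcal X_0=\{0\}$. For small $\varepsilon>0$, the solutions with data in $\mathcal X_\varepsilon$ are $O(\varepsilon)$. The set $\mathcal X_\varepsilon$ is a locally maximal hyperbolic set of $\Psi$, conjugate to the full shift on $J^k$ symbols, and*
$$\frac{2k\log J}{\log(3S)}\le\dim_H\mathcal X_\varepsilon\le\frac{2k\log J}{\log(S/5)}. \tag{6}$$

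*Proof.* If $\varepsilon=0$, each $\xi_i$ is nondecreasing. Boundedness of $x_i$ forces $\xi_i\equiv0$, and then $x_i\equiv0$.

*A priori bound.* For $\varepsilon>0$ put $(x,\xi)=\varepsilon(X,\Xi)$. Then
$$X_i'=A_1\Xi_i,\qquad\Xi_i'=A_2\big(3\varepsilon\beta X_i^2+\delta_\varepsilon F(X_i)/16\big),\qquad A_1,A_2\in[\tfrac12,2].$$
So $\Xi_i$ decreases only while $X_i\in(0,1)$, and by at most $\frac12$ in a time interval of length $16$.

While $\Xi_i\ge1$, the variable $X_i$ crosses $(0,1)$ at most once, in time at most $2$. Hence $\Xi_i(t_0)>2$ would give $\Xi_i\ge\frac32$ for all later times, contradicting boundedness. The same argument backwards in time excludes $\Xi_i<-2$.

Each period spent outside $(0,1)$ increases $\Xi_i$ by at least $7/16$. So $X_i$ visits $(0,1)$ in every ten periods. Thus $(X,\Xi)$ is bounded independently of $\varepsilon$.

*A recurrence.* As $\varepsilon\to0$, the map from time $14$ to time $30$ converges in $C^1_{\rm loc}$ to
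$$(X,\Xi)\mapsto\big(X+16\,\Xi+F(X),\ \Xi+F(X)/16\big),$$
with $F$ applied componentwise. To see this, rescale time on $\operatorname{supp}\delta_\varepsilon$ and use continuous dependence for ODEs. So, with $X_m=X(14+16m)$, the pair $(X_{m-1},X_m)$ gives coordinates on any fixed ball, and the dynamics becomes
$$X_{m+1}-2X_m+X_{m-1}=F(X_m)+\mathcal R(X_{m-1},X_m). \tag{7}$$
For small $\varepsilon$ we have $|\mathcal R|\le1$ and $\operatorname{Lip}\mathcal R\le\frac12$ in the maximum norm.

Consider one component of a bounded solution. Its second difference is always at least $-5$, and is at least $13$ when $X_m\notin(0,1)$. Looking at indices where $X_m$ is close to its supremum gives $\sup X_m\le1$.

At an index where $X_m-X_{m-1}$ is close to its supremum, we likewise have $X_m\in(0,1)$. Then $X_{m+1}-X_m\le1$, so $X_m-X_{m-1}\le6$. Reversing the index gives $|X_m-X_{m-1}|\le6$ for all $m$. All second differences are now at most $12$. Therefore every $X_m$ lies in $(0,1)$, and (7) gives $|F(X_m)|\le3$.

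*Coding.* Each solution thus has an itinerary $\nu_m\in\{1,\dots,J\}^k$. Given an itinerary, (7) reads, componentwise,
$$X_m=c_{\nu_m}+(-1)^{\nu_m}S^{-1}\big(X_{m+1}-2X_m+X_{m-1}-\mathcal R(X_{m-1},X_m)\big). \tag{8}$$
The right side maps $\prod_m\mathcal I_{\nu_m}$ to itself and contracts by $5/S$. So each itinerary has exactly one solution.

For a solution $(Z_m)$ of the linearization of (7),
$$|Z_{m+1}|+|Z_{m-1}|+\tfrac12\max(|Z_{m-1}|,|Z_m|)\ge(S-2)|Z_m|.$$
If one of $|Z_{m\pm1}|$ is at most $|Z_m|$, the other is at least $2|Z_m|$. This is the cone criterion for hyperbolicity.

*Dimension.* Take two solutions $X,\tilde X$. Put $q=\min\{|m|:\nu_m\ne\tilde\nu_m\}$ and $\Delta_m=\max(|X_{m-1}-\tilde X_{m-1}|,|X_m-\tilde X_m|)$. Iterating (8) gives $\Delta_0\le C(S/5)^{-q}$. For $|m|<q$, (7) shows that $\Delta_m$ and $\Delta_{m+1}$ differ by a factor of at most $3S$. The $\mathcal I_\nu$ are separated, so $\Delta_0\ge C^{-1}(3S)^{-q}$. The full shift with the metric $\rho^{-q}$ has dimension $2k\log J/\log\rho$, and (6) follows. ∎

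### 2.4 The return map

Identify $(x,\xi,y,\eta)$ with the unit covector at $t=0$ that has $\tau>0$. The metric is invariant under translations of $y$ in the coordinates (4), and of $\tilde y$ in the trunk. Near a focal set, $\partial_{y_1}$ is a Euclidean rotation field, so this symmetry continues through the foci. Hence, for $y$ near $Q_j$ and small $x,\xi,\eta$, the return map is
$$\kappa(x,\xi,y,\eta)=\big(\Psi_j(x,\xi,\eta),\ \phi_j(y)+Y_j(x,\xi,\eta),\ L^{-1}\eta\big), \tag{9}$$
with $\Psi_j=\Psi$ and $Y_j=0$ at $\eta=0$.

Let $K^+_{\varepsilon,\Lambda}$ be the flow-out of
$$\mathcal K=\mathcal X_\varepsilon\times\mathcal C_\Lambda\times\{\eta=0\}.$$
Let $K^-_{\varepsilon,\Lambda}$ be its time reversal and $K_{\varepsilon,\Lambda}$ the union of the two. Abbreviate $G_0=G_{0,\Lambda_0}$ and $K_0=K_{0,\Lambda_0}$. Note that $K_{\varepsilon,\Lambda}\to K_0$ as $(\varepsilon,\Lambda)\to(0,\Lambda_0)$.

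**Lemma 4.** *(a) There is a neighbourhood $\mathcal N$ of $K_0$ such that, for $(\varepsilon,\Lambda)$ near $(0,\Lambda_0)$, every complete unit geodesic of $G_{\varepsilon,\Lambda}$ staying in $\mathcal N$ belongs to $K_{\varepsilon,\Lambda}$.*

*(b) If $Z$ is a small enough compact neighbourhood of $\pi(K_0)$ in $\Omega$, every complete unit geodesic of $G_0$ contained in $Z$ belongs to $K_0$.*

*Proof.* (a) For small $\mathcal N$ we may assume $\dot t>0$, and the geodesic follows one of the beams on each turn. Each turn multiplies $\eta$ by $L^{-1}$, so boundedness in both time directions forces $\eta=0$. Then $y\in\mathcal C_\Lambda$ and $(x,\xi)\in\mathcal X_\varepsilon$ by the definitions of these sets.

(b) The focal points form a totally disconnected subset of $\pi(K_0)$. Away from them, $\pi(K_0)$ is locally the product of a geodesic segment and a totally disconnected set. So a unit geodesic contained in $\pi(K_0)$ shares a segment with a geodesic of $K_0$, and therefore belongs to $K_0$.

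For small $Z$, every complete unit geodesic in $Z$ stays in $\mathcal N$. Otherwise, shrinking $Z$ and passing to a limit would give a geodesic in $\pi(K_0)$ that is not in $K_0$. Now apply (a). ∎

## 3. Placing the model in $\mathbb R^n$

**Lemma 5.** *There is a metric $g_0$ on $\mathbb R^n$, Euclidean outside a compact set, that contains an isometric copy of a neighbourhood of $\pi(K_0)$ in $(\Omega,G_0)$ and whose trapped set at energy $1$ is exactly $K_0$.*

*Proof.* Write $\Omega=\mathbb R_{x_1}\times\Omega'$, and embed $\Omega'=\mathbb T\times\mathbb R^{n-2}$ as an open subset of $S^{n-1}$. Then $G_0=dx_1^2+\mu_{x_1}$, where
$$\partial_{x_1}\mu_{x_1}=6\beta x_1^2e^{2V_0}dt^2\ge0.$$
Take $Z=[-c,c]\times Z'$ as in Lemma 4(b), with $c<\frac12$. Choose smooth functions as follows:

- $\psi_0\in C_c^\infty(\Omega';[0,1])$ equals $1$ near $Z'$;
- $e_1(x_1)$ vanishes on $[-c,c]$ and has $e_1'>0$ elsewhere;
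- $e_2\ge0$ on $S^{n-1}$ vanishes exactly on $Z'$.

Let $\mu^\circ$ be the round metric. If $e_1,e_2$ are small, then
$$\tilde\mu_{x_1}=\psi_0\mu_{x_1}+(1-\psi_0)\mu^\circ+(e_1+x_1e_2)\mu^\circ,\qquad|x_1|\le1,$$
is a family of metrics on $S^{n-1}$. Its $x_1$-derivative is nonnegative, and is positive definite outside $Z$. On $Z$ it agrees with $\mu_{x_1}$ to first order.

Choose a smooth $R(r)$ with $R'>0$ and $R(r)=r$ for small and for large $r$, such that
$$R^2\mu^\circ<\tilde\mu_{r-2}\ \text{ on }[1,\tfrac32],\qquad R^2\mu^\circ>\tilde\mu_{r-2}\ \text{ on }[\tfrac52,3].$$
Let $\chi\in C_c^\infty((1,3))$ equal $1$ on $[\frac32,\frac52]$ and be monotone on each side. In polar coordinates on $\mathbb R^n$, with $x_1=r-2$, put
$$g_0=dr^2+\hat\mu_r,\qquad\hat\mu_r=\chi\tilde\mu_{r-2}+(1-\chi)R^2\mu^\circ.$$
Then $\partial_r\hat\mu_r\ge0$, with strict positivity outside $Z$.

Geodesics through the origin are radial and unbounded. Any other geodesic $(r,\omega)$ satisfies $\ddot r=\frac12\partial_r\hat\mu_r(\dot\omega,\dot\omega)\ge0$. If it is bounded, $r$ is constant, so it lies in $Z$. It is then a geodesic of $G_0$, and Lemma 4(b) applies. ∎

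We also use *upper semicontinuity of trapped sets*. Suppose the coefficients of symbols $p_i$ of operators (1) converge in $C^1$ to those of $p_0$, and agree with them outside a fixed compact set. Then the trapped set of $p_i$ in a compact set of positive energies eventually lies in any given neighbourhood of that of $p_0$. Indeed, all these trajectories lie in one compact set. By Arzelà–Ascoli, any sequence of them has a subsequence converging to a bounded trajectory of $p_0$.

Fix $\psi_1\in C_c^\infty(\operatorname{int}Z)$ equal to $1$ near $\pi(K_0)$.

### Proof of Theorem 1, parts 1 and 2

Take $(k,l)=(1,n-2)$ if $d<n+2$, and $(k,l)=(n-3,2)$ otherwise. In both cases $\theta_0=(d-2)/(2k+l)$ lies in $(0,1)$.

Put $S=J^{1/\theta_0}$. As $J\to\infty$, both bounds in (6) tend to $2k\theta_0$. So we can fix $J$ such that $S\ge12J$ and $d-2-\dim_H\mathcal X_\varepsilon$ stays in a compact subset of $(0,l)$ for all small $\varepsilon>0$. Using (3), define $\Lambda_\varepsilon$ by
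$$2+\dim_H\mathcal X_\varepsilon+d_{\Lambda_\varepsilon}=d.$$
Choose a sequence $\varepsilon\to0$ along which $\Lambda_\varepsilon$ converges, and let $\Lambda_0>2$ be the limit. Construct $g_0$ with this $\Lambda_0$ and set
$$g=g_0+\psi_1\,(G_{\varepsilon,\Lambda_\varepsilon}-G_0).$$
These smooth metrics converge to $g_0$ in $C^1$. Fix $\varepsilon$ far enough along the sequence; it does not depend on $h$. Semicontinuity and Lemma 4(a) give $K(1)=K_{\varepsilon,\Lambda_\varepsilon}$, and $g$ equals the model metric near $\pi(K(1))$.

By (9), $d\kappa$ on $\mathcal K$ is block triangular, with the uniformly hyperbolic diagonal blocks $L^{-1}$, $d\Psi$ and $L$. A constant rescaling of the blocks makes the off-diagonal terms arbitrarily small. Since hyperbolicity is an open condition, $\mathcal K$ is hyperbolic. It is conjugate to the full shift on $NJ^k$ symbols. Other energies follow by homogeneity, which proves part 1.

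The set $K(I)$ is locally diffeomorphic to $\mathcal X_\varepsilon\times\mathcal C_{\Lambda_\varepsilon}\times[0,1]^2$. Hausdorff dimension is additive on a product when one factor has equal Hausdorff and Minkowski dimensions [Fa, Chapter 7]. Hence $\dim_HK(I)=d$.

If $k=1$, then $\mathcal X_\varepsilon$ is a horseshoe of a smooth surface map, so its Hausdorff and Minkowski dimensions agree [Pe, §22]. Then $K(I)$ has Minkowski dimension $d$, and so also packing dimension $d$. ∎

### The construction for Theorem 2

Take $(k,l)=(1,n-2)$, choose $\Lambda_0$ with $d_{\Lambda_0}=d-1$, and put
$$p=|\cdot|^2_{g_0}-\varepsilon\,\psi_1\,\beta(t)\,x\,(\tau-1)^2.$$
For small $\varepsilon>0$ this is the symbol of an operator (1). By semicontinuity, $K([\frac12,\frac32])$ is close to the corresponding trapped set of $g_0$, where $\psi_1=1$. As in Lemma 4(a), its trajectories have $\eta=0$, and $y\in\mathcal C_{\Lambda_0}$ at $t=0$. They also satisfy
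$$\dot x=2\xi,\qquad\dot\xi=\beta(t)\big(6x^2e^{-2V_0}\tau^2+\varepsilon(\tau-1)^2\big)\ge0.$$
Boundedness forces $\xi\equiv0$. It follows that $\tau=1$ where $\beta>0$, and that $x\equiv0$.

Conversely, the perturbation vanishes to second order on $K_0^+$. So $K([\frac12,\frac32])=K(1)=K_0^+$, and all three dimensions of this set equal $1+d_{\Lambda_0}=d$. The return map still has the form (9), with a different $\Psi$.

## 4. Absence of resonances

Let $P$ be the operator of either theorem. Let $\tilde P$ be obtained from it by complex scaling outside a large ball containing the perturbation and $\operatorname{supp}\chi$. If (NR) fails, there are a sequence $h\to0$, numbers $z$ and functions $u$ with
$$z\to E\in I,\qquad\operatorname{Im}z=O(h),\qquad\|u\|=1,\qquad(\tilde P-z)u=O(h^\infty).$$
Let $\Gamma_+\subset p^{-1}(E)$ be the set of points whose backward trajectory is bounded. Inside the ball,
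$$\operatorname{WF}_h(u)\subset\Gamma_+,\qquad\operatorname{WF}_h(u)\cap K(E)\ne\emptyset. \tag{10}$$
This is the standard consequence of ellipticity and propagation of singularities for $\tilde P$ [DZ, §6.2].

In Theorem 2, (10) forces $E=1$. In Theorem 1 we rescale $h$ so that $E=1$. Write $K^\pm$ for the parts of $K(1)$ with $\pm\dot t>0$. We will show that $\operatorname{WF}_h(u)$ misses both, contradicting (10). We begin with $K^+$.

Write $y=(y^u,y^s)=(y_1,y')$, so that $L$ expands $y^u$ and contracts $y^s$, by a factor of at least $2$. Accordingly $\phi_j=\phi_j^u\times\phi_j^s$ and $\mathcal K=\mathcal X\times\mathcal C^u\times\mathcal C^s\times\{0\}$, with
$$\mathcal C^u=\bigsqcup_j\mathcal C_j^u,\quad\mathcal C_j^u=(\phi_j^u)^{-1}\mathcal C^u,\qquad\mathcal C^s=\bigsqcup_j\mathcal C_j^s,\quad\mathcal C_j^s=\phi_j^s\,\mathcal C^s.$$
Let $\mathcal K_j=\mathcal K\cap\{y^u\in\mathcal C^u_j\}$.

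We use the left quantization $\operatorname{Op}$ and the standard calculus [Zw1]. Phases and symbols depend smoothly on the bounded parameters $\operatorname{Re}z$ and $\operatorname{Im}z/h$. Since $z\to1$, wavefront sets are transported by the dynamics at energy $1$.

### Step 1: reduction to the section

We recall the standard construction of the quantum return map (compare [SZ1, NSZ1]). Along $K^+$ we have $\partial_\tau p=\dot t>0$, so $\tau$ is a simple root of $p=\operatorname{Re}z$ nearby. Solving for symbols order by order gives
$$P-z=B'\,(hD_t-B(t))\quad\text{microlocally near }K^+.$$
Here $B'$ is elliptic, and $B(t)$ is a pseudodifferential operator in $(x,y)$ with real principal symbol. The propagator $U(t_1,t_0)$ of $hD_t-B(t)$ is uniformly bounded on $L^2$. It is an elliptic Fourier integral operator quantizing the Poincaré map.

Let $u_+$ be $u$ cut off microlocally to a small neighbourhood of $K^+$. The factorization has the following standard consequences.

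- **(T1)** $u_+|_{t=t_1}=U(t_1,t_0)\,u_+|_{t=t_0}$ microlocally near $K^+\cap\{t=t_1\}$. The same holds for any microlocal solution along a segment of $K^+$.
- **(T2)** $\operatorname{WF}_h(u_+|_{t=0})\subset\Gamma_+$. If this wavefront set misses $\mathcal K$, then $\operatorname{WF}_h(u)$ misses $K^+$.
- **(T3)** The term $h^2W$ changes $B$ by $O(h^2)$. By Egorov's theorem, it changes $U(16,0)$ near $\mathcal K$ by a right factor $1+h\operatorname{Op}(c)$, with $c$ bounded in $C_c^\infty$.

### Step 2: the return operator for $W=0$

**The trunk.** In the coordinates $(t,x,\tilde y)$, the coefficients of $P$ near $\pi(K^+)$ do not depend on $\tilde y$. So the symbol of $B(t)$ can be taken independent of $\tilde y$ and compactly supported in the other variables. Hence, microlocally near $K^+$,
$$U(16,10)=L_*U_0,\qquad L_*f(x,y)=f(x,L^{-1}y),$$
where $U_0$ is uniformly bounded on $L^2(\mathbb R^{k+l})$ and commutes with translations in $y$.

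**The beams.** Let $|\xi|\le\frac12$, let $\eta$ be small, and put $\omega=(z-|\xi|^2-|\eta'|^2)^{1/2}$. In the coordinates (4), the function $e^{i(x\cdot\xi+y\cdot\eta)/h}v(t)$ is annihilated by $P-z$ when
$$-h^2a_j^{-1}(a_jv')'+(\eta_1^2a_j^{-2}-\omega^2)v=0. \tag{11}$$
For even $j$, this has an exact forward plane wave solution.

For odd $j$, fix $s_1>0$ such that the metric is Euclidean within $3s_1$ of the focal sets. At distance at least $s_1$ from $t=3,5$, equation (11) has no turning points when $\eta_1$ is small. On each of these three intervals it has a forward WKB solution modulo $O(h^\infty)$, unique up to a constant factor. At $\eta_1=0$ this solution is $|a|^{-1/2}e^{i\omega t/h}(1+O(h))$.

To cross a focus, use the Cartesian coordinates $\mathbf z=s(\cos\vartheta,\sin\vartheta)$, where $s=t-t_0$ and $\vartheta=y_1-\alpha_j$. Take $\chi_2\in C_c^\infty((-1,1))$ equal to $1$ on $[-\frac12,\frac12]$. The function
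$$\int e^{\frac ih(\omega\,\mathbf z\cdot(\cos\varphi,\sin\varphi)+\eta_1\varphi)}\chi_2(\varphi)\,d\varphi
=e^{i\eta_1\vartheta/h}\int e^{\frac ih(\omega s\cos\varphi+\eta_1\varphi)}\chi_2(\varphi+\vartheta)\,d\varphi$$
is annihilated by $-h^2\Delta_{\mathbf z}-\omega^2$ in the whole plane.

Let $s_1\le|s|\le2s_1$, $|\vartheta|\le w$, and $\eta_1$ be small. The last integral has a single stationary point, which is nondegenerate and close to $\varphi=0$. Modulo $O(h^\infty)$ the integral is therefore independent of $\vartheta$, and it is a forward WKB solution of (11) on each side of the focus. At $\eta_1=0$, stationary phase evaluates it as
$$\Big(\frac{2\pi h}{\omega|s|}\Big)^{1/2}e^{i\omega s/h}\,e^{-\frac{i\pi}4\operatorname{sgn}s}\,(1+O(h)).$$
Each focus thus contributes the factor $-i$, and the two together contribute $-1$.

Matching these pieces gives, for every $j$, a solution modulo $O(h^\infty)$ along the whole beam. In the coordinates of $\Omega$, it is a forward plane wave near each end. Its trace at $t=0$ is $e^{i(x\cdot\xi+y\cdot\eta)/h}$, and its trace at $t=10$ is $m_j(\xi,\eta)\,e^{i(x\cdot\xi+(y-b_j)\cdot\eta)/h}$. Here $m_j$ is $e^{i\Phi_j(\xi,\eta)/h}$ times a symbol of order $0$, with $\Phi_j$ real and smooth, and
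$$m_j(\xi,0)=(-1)^je^{10i\sqrt{z-|\xi|^2}/h}\,(1+O(h)). \tag{12}$$
Multiply all the $m_j$ by one cutoff equal to $1$ near $\{|\xi|\le\frac14,\ \eta=0\}$. Superposing these solutions and using (T1) gives
$$U(10,0)=e^{-ib_j\cdot D_y}\,m_j(hD_x,hD_y)\quad\text{microlocally near }\mathcal K_j.$$

### Step 3: the cancellation

Now allow any $W$. Let $\chi_0(x,\xi,\eta)\in C_c^\infty$ equal $1$ near $\mathcal X\times\{0\}$. On $L^2(\mathbb R^{k+l})$ define
$$M_j=L_*U_0\,e^{-ib_j\cdot D_y}m_j(hD)\operatorname{Op}(\chi_0)\,(1+h\operatorname{Op}(c)),\qquad M=\sum_{j=1}^NM_j.$$
These operators are uniformly bounded. By Step 2 and (T3), $M_j=U(16,0)$ microlocally near $\mathcal K_j$. For $\operatorname{supp}\chi_0$ small, translation invariance shows that $M_j$ quantizes the map $\kappa_j$ given by formula (9) for *all* $y\in\mathbb R^l$.

**Lemma 6.** *There are $C,\nu>0$ such that $\|M^q\|_{L^2\to L^2}\le Ch^{-2\nu}2^{-q}$ for all $q\ge1$ and all small $h$.*

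*Proof.* Put $m=\sum_je^{-ib_j\cdot\eta/h}m_j$. Since $N$ is even and $\operatorname{Im}z=O(h)$, (12) gives $m(\xi,0)=O(h)$. Also $m=O(1)$ and $\partial_\eta m=O(h^{-1})$. Hence
$$|m(\xi,h\zeta)|\le C\min(1,h+|\zeta|).$$
Let $\zeta=(\zeta^u,\zeta^s)$ be the non-semiclassical Fourier variable of $y$. The operator $M'=U_0\,m(hD)\operatorname{Op}(\chi_0)$ commutes with translations in $y$. It acts on $\hat f(\cdot,\zeta)\in L^2(\mathbb R^k)$ with norm at most $C_1\min(1,h+|\zeta|)$.

Put $\sigma=1/(16C_1)$ and choose $\nu>0$ with $C_1(3/4)^\nu\le\frac14$. Define
$$\varpi(\zeta)=\Big(\frac{\sigma+|\zeta^u|}{\sigma+|\zeta^s|}\Big)^\nu,\qquad\|f\|_\varpi=\|\varpi(D_y)f\|.$$
Since $\det L=1$, we have $\|L_*f\|_\varpi=\|\varpi(L^{-1}D_y)f\|$. Moreover,
$$\frac{\varpi(L^{-1}\zeta)}{\varpi(\zeta)}\le\Big(\frac{\sigma+|\zeta^u|/2}{\sigma+|\zeta^u|}\Big)^\nu\Big(\frac{\sigma+|\zeta^s|}{\sigma+2|\zeta^s|}\Big)^\nu\le1.$$
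If $\max(|\zeta^u|,|\zeta^s|)\ge\sigma$, this ratio is at most $(3/4)^\nu$. Otherwise $C_1(h+|\zeta|)\le\frac14$ for small $h$. The two cases together give
$$\|L_*M'f\|_\varpi\le\tfrac14\|f\|_\varpi.$$

Next, $\varpi(\zeta+\zeta')\le(1+|\zeta'|/\sigma)^{2\nu}\varpi(\zeta)$, so multiplication by $e^{iy\cdot\zeta'}$ has weighted norm $O(\langle\zeta'\rangle^{2\nu})$. Expanding $c$ in a Fourier integral in $y$ gives
$$\operatorname{Op}(c)=\int e^{iy\cdot\zeta'}\,\hat c(x,\zeta',hD_x,hD_y)\,d\zeta'.$$
The operators $\hat c(x,\zeta',hD_x,hD_y)$ commute with $\varpi(D_y)$ and have norm $O(\langle\zeta'\rangle^{-\infty})$. So $\operatorname{Op}(c)$ is uniformly bounded for $\|\cdot\|_\varpi$. Therefore $\|Mf\|_\varpi\le\frac12\|f\|_\varpi$ for small $h$.

Functions in the range of $M$ have Fourier support in $|\zeta|\le C/h$, where $C^{-1}h^\nu\le\varpi\le Ch^{-\nu}$. Converting back to the $L^2$ norm proves the lemma. ∎

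### Step 4: conclusion

Fix a small $\varrho>0$, much smaller than the distances between the sets $\mathcal C_j^s$. Take $\operatorname{supp}\chi_0$ so close to $\mathcal X\times\{0\}$ that $|Y_j|\le\varrho/10$ on it. Put
$$\mathcal S=\{\operatorname{dist}(y^s,\mathcal C^s)\le\varrho\},\qquad
\mathcal B=\mathcal S\cap\{\operatorname{dist}(y^u,\mathcal C^u)\le\varrho,\ (x,\xi,\eta)\in\operatorname{supp}\chi_0\}.$$
Then $\mathcal B$ is a compact neighbourhood of $\mathcal K$. We take it so small that the true return map $\kappa$ equals $\kappa_j$ on its part near $\mathcal K_j$.

Let $\theta(y^u)$ be a cutoff supported within $\varrho$ of $\mathcal C^u$ and equal to $1$ within $2\varrho/3$ of it. Over $\operatorname{supp}\chi_0$, formula (9) gives two facts:

- if $\kappa_j(\rho)\in\operatorname{supp}\theta$, then $y^u(\rho)$ is within $0.55\varrho$ of $\mathcal C_j^u$;
- if $\rho\in\mathcal S$, then $y^s(\kappa_j\rho)$ is within $0.6\varrho$ of $\mathcal C_j^s$.

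By Egorov's theorem, the first fact gives
$$\theta M(1-\theta)=O_{L^2\to L^2}(h^\infty). \tag{13}$$
If $v$ is polynomially bounded and compactly microlocalized in $\mathcal S$, the two facts show that the same is true of $\theta Mv$, and that
$$\operatorname{WF}_h(\theta Mv)\subset\kappa\big(\operatorname{WF}_h(v)\cap\mathcal B\big). \tag{14}$$

Take $\chi_1\in C_c^\infty(\operatorname{int}\mathcal B)$ equal to $1$ near $\mathcal K$, and set
$$f=\operatorname{Op}(\chi_1)(u_+|_{t=0}),\qquad f_1=f-\theta Mf.$$
Both functions are polynomially bounded and compactly microlocalized in $\mathcal S$. By (T2) and (14), their wavefront sets lie in $\Gamma_+$.

Near $\kappa(\mathcal K_j)$ we have $f=M_jf$ microlocally, by (T1). There we also have $M_if=0$ microlocally for $i\ne j$, by the second fact. The sets $\kappa(\mathcal K_j)$ cover $\mathcal K$. So $\operatorname{WF}_h(f_1)$ is a compact subset of $\Gamma_+\setminus K(1)$.

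A point of $\Gamma_+$ whose forward iterates all lie in $\mathcal B$ is trapped. By compactness there is therefore $i_0$ such that no $\rho\in\operatorname{WF}_h(f_1)$ has $\kappa^i\rho\in\mathcal B$ for all $0\le i<i_0$. By (14),
$$(\theta M)^{i_0}f_1=O(h^\infty). \tag{15}$$

Fix any $C_2>0$ and let $q=\lceil C_2\log_2(1/h)\rceil$. Write
$$f=\sum_{i<i_0}(\theta M)^if_1+\sum_{i_0\le i<q}(\theta M)^if_1+(\theta M)^qf.$$
A product of at most $q$ uniformly bounded operators is polynomially bounded in $h^{-1}$. So the second sum is $O(h^\infty)$ by (15). For the same reason, (13) and Lemma 6 give
$$(\theta M)^q=\theta M^q+O(h^\infty)=O(h^{C_2-2\nu}).$$
Since $C_2$ is arbitrary,
$$f=\sum_{i<i_0}(\theta M)^if_1+O(h^\infty).$$
By (14), each term of this finite sum has wavefront set in the invariant set $\Gamma_+\setminus K(1)$. So $\operatorname{WF}_h(f)$ misses $\mathcal K$, and (T2) gives $\operatorname{WF}_h(u)\cap K^+=\emptyset$. This contradicts (10) in the setting of Theorem 2, and proves that theorem.

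For Theorem 1 it remains to treat $K^-$. Use the section $\{t=10\}$ and run $t$ backwards. A trajectory again passes first through a beam and then through the trunk. The affine maps are now $y\mapsto L^{-1}(y-b_j)$, with invariant set $L^{-1}\mathcal C_\Lambda$, and the odd beams still contain two foci. Steps 1–4 therefore apply with $(L,b_j)$ replaced by $(L^{-1},-b_j)$ and $(y^u,y^s)=(y',y_1)$. They give $\operatorname{WF}_h(u)\cap K^-=\emptyset$, contradicting (10). This proves part 3.

The last assertion of Theorem 1 follows by taking $h=1/\operatorname{Re}\lambda$ and $z=h^2\lambda^2$. ∎

## References

- [AA] S. Aubry, G. Abramovici, *Chaotic trajectories in the standard map. The concept of anti-integrability*, Physica D 43 (1990).
- [BT] V. Baladi, M. Tsujii, *Anisotropic Hölder and Sobolev spaces for hyperbolic diffeomorphisms*, Ann. Inst. Fourier 57 (2007).
- [BR] V. Bangert, N. Röttgen, *Isoperimetric inequalities for minimal submanifolds in Riemannian manifolds: a counterexample in higher codimension*, arXiv:1004.3188.
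- [BFRZ] J.-F. Bony, S. Fujiié, T. Ramond, M. Zerzeri, *Counter-examples to the fractal Weyl law for semiclassical resonances*, arXiv:2512.03773.
- [CP] Y. Chaubet, V. Petkov, *Dynamical zeta functions for billiards*, arXiv:2201.00683.
- [Cu] T. Cunningham, *Improved fractal Weyl bounds matching improved spectral gaps for hyperbolic surfaces and open quantum maps*, arXiv:2602.20392.
- [DZ] S. Dyatlov, M. Zworski, *Mathematical Theory of Scattering Resonances*, AMS, 2019.
- [Fa] K. Falconer, *Fractal Geometry*, 3rd ed., Wiley, 2014.
- [FRS] F. Faure, N. Roy, J. Sjöstrand, *Semi-classical approach for Anosov diffeomorphisms and Ruelle resonances*, Open Math. J. 1 (2008).
- [LSZ] W. Lu, S. Sridhar, M. Zworski, *Fractal Weyl laws for chaotic open systems*, Phys. Rev. Lett. 91 (2003).
- [NSZ1] S. Nonnenmacher, J. Sjöstrand, M. Zworski, *From open quantum systems to open quantum maps*, Comm. Math. Phys. 304 (2011).
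- [NSZ2] S. Nonnenmacher, J. Sjöstrand, M. Zworski, *Fractal Weyl law for open quantum chaotic maps*, Ann. of Math. 179 (2014).
- [NZ] S. Nonnenmacher, M. Zworski, *Distribution of resonances for open quantum maps*, Comm. Math. Phys. 269 (2007).
- [Pe] Ya. Pesin, *Dimension Theory in Dynamical Systems*, Univ. of Chicago Press, 1997.
- [Sch] E. Schenck, *Resonances near the real axis for manifolds with hyperbolic trapped sets*, arXiv:1806.06745.
- [Sj] J. Sjöstrand, *Geometric bounds on the density of resonances for semiclassical problems*, Duke Math. J. 60 (1990).
- [SZ1] J. Sjöstrand, M. Zworski, *Quantum monodromy and semi-classical trace formulae*, J. Math. Pures Appl. 81 (2002).
- [SZ2] J. Sjöstrand, M. Zworski, *Fractal upper bounds on the density of semiclassical resonances*, Duke Math. J. 137 (2007).
- [So] L. Soares, *Resonance counting and spectral gaps for hyperbolic surfaces via Fourier decay*, arXiv:2610.17276.
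- [Zw1] M. Zworski, *Semiclassical Analysis*, AMS, 2012.
- [Zw2] M. Zworski, *Mathematical study of scattering resonances*, Bull. Math. Sci. 7 (2017).
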